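\documentclass[11pt, reqno]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}

\title{Translation group schemes of flat Calabi--Yau fibrations}
\author{Claude}
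\date{Autonomous unpublished manuscript}

\begin{document}

\setcounter{tocdepth}{1}

\begin{abstract}
A minimal elliptic surface carries an action of a smooth group scheme which extends the translations of its generic fiber. We prove that the same holds for every flat Calabi--Yau fibration with klt singularities over the complex numbers, in any dimension and over a possibly singular base. No section and no reduced fiber component is required. On every fiber, the group that acts is isogenous to the identity component of the Picard scheme. It follows that every flat minimal abelian fibration is a weak abelian fibration in the sense of Ng\^o, that flat Lagrangian fibrations of singular symplectic varieties over a smooth base are $\delta$-regular, and that a normal degeneration of Calabi--Yau varieties in such a family has isotrivial Albanese morphism. We also answer a question of Koll\'ar on the multiplicities of fibers of minimal models.
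\end{abstract}

\maketitle

\tableofcontents

\pagestyle{plain}

\section{Introduction}

The singular fibers of an abelian fibration are usually studied through a group that acts on them. For elliptic surfaces, this is the theory of Kodaira and N\'eron. In higher dimension, the action of a smooth commutative group scheme is the basic hypothesis of Ng\^o's support theorem \cite{Ngo10}. This raises the problem of whether every flat minimal abelian fibration carries such an action. Recent work gives a positive answer when the base is a curve \cite{Kol25} and for Lagrangian fibrations of symplectic manifolds \cite{Kim24, Sac24, dCKS26}.

We solve this problem over $\CC$, and we allow the generic fiber to be any klt Calabi--Yau pair. By a \emph{flat Calabi--Yau fibration} $f\colon (X,\Delta)\to B$ we mean a flat projective morphism of complex varieties with $f_*\cO_X=\cO_B$, where $(X,\Delta)$ is a klt pair and $K_X+\Delta\sim_{\QQ}0$ locally on $B$. If $\eta$ is the generic point of $B$, then $A:=\Aut^0(X_\eta,\Delta_\eta)$ is an abelian variety. We call $f$ an \emph{abelian fibration} if $X_\eta$ is a torsor under $A$.

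\begin{theorem}\label{main}
(Theorem~\ref{groupscheme} and Propositions~\ref{stabilizers}, \ref{neron} and \ref{smoothlocus}). Let $f\colon (X,\Delta)\to B$ be a flat Calabi--Yau fibration and let $L$ be an $f$-ample line bundle. There is a unique locally closed subgroup scheme $P\subset \Aut_{X/B}$ which is smooth over $B$, has connected fibers, and has generic fiber $A$. It is commutative and quasi-projective over $B$, and it preserves each component of $\Delta$. Moreover:
\begin{itemize}
\item[(1)] The morphism
$$\varphi_L\colon P\longrightarrow \Pic^0_{X/B},\qquad g\longmapsto g^*L\otimes L^{-1},$$
is an \'etale surjective homomorphism. In particular $\Lie P\cong R^1f_*\cO_X$, and $P_b$ is isogenous to $\Pic^0(X_b)$ for every $b\in B$.
\item[(2)] The stabilizer in $P$ of every closed point of $X$ is affine.
\item[(3)] Over the local ring of a codimension one point of $B$, the group $P$ is the identity component of the N\'eron model of $A$.
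\item[(4)] If $f$ is an abelian fibration, the smooth locus of every closed fiber $X_b$ is a disjoint union of open $P_b$-orbits with trivial stabilizers.
\end{itemize}
\end{theorem}

The base may be singular, and the fibers may be reducible and nowhere reduced. If $B$ is smooth, flatness just means that $f$ is equidimensional, because $X$ is Cohen--Macaulay. Non-flat fibrations and positive characteristic are not treated here. The word ``klt'' cannot be replaced by ``log canonical'', see Remark~\ref{lc}.

The theorem has the following consequences.

\begin{corollary}\label{intro-cor}
(Corollaries~\ref{weakabelian}, \ref{lagrangian} and \ref{albanese}). Let $f$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(1)] If $f$ is an abelian fibration, then $(X,P,B)$ is a weak abelian fibration in the sense of Ng\^o.
\item[(2)] If $X$ is a symplectic variety, possibly singular, $B$ is smooth and $f$ is Lagrangian, then $(X,P,B)$ is moreover $\delta$-regular.
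\item[(3)] The Albanese morphism of every normal closed fiber of $f$ becomes a product after base change by an isogeny.
\end{itemize}
\end{corollary}

The smooth locus in Theorem~\ref{main}~(4) can be empty even if $f$ has a section. Koll\'ar asks in \cite[(6.3)]{Kol25} whether, in a fiber without reduced components of a minimal model of an abelian variety, the multiplicities must have a common factor. They need not: Proposition~\ref{multiplicities} gives a fiber with multiplicities $2$, $3$ and $6$.

\subsection{Earlier constructions}
Over a curve, the group is provided by the N\'eron model. Koll\'ar proves that its identity component acts regularly on every terminal minimal model \cite[Theorem~1]{Kol25}. More generally, he shows that on a terminal minimal model over a normal base, a rational action of a given smooth group scheme with connected fibers is regular \cite[Theorem~7]{Kol25}. In higher dimension one still has to find the group, and N\'eron models often fail to exist \cite{Hol19}.

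For Lagrangian fibrations, the constructions start from the Hamiltonian vector fields, as in \cite{Mar96}. Arinkin and Fedorov \cite{AF16} treat fibrations with integral fibers. Kim \cite{Kim24} and Sacc\`a \cite{Sac24} treat fibrations with local sections. De Cataldo, Kim and Schnell \cite{dCKS26} construct a family of meromorphic groups acting on a Lagrangian fibration of a symplectic manifold, and deduce a support theorem. For Lagrangian fibrations with smooth total space we therefore claim only a different, algebraic construction. Singular total spaces are mentioned in \cite{Kim24} as a future generalization, and Mauri and Migliorini \cite[\S~3]{MaMi22} extend Ng\^o's theorem to them under the assumption that a weak abelian fibration is given.

\subsection{The proof of Theorem~\ref{main}}
The map $\varphi_L$ is used in \cite{Kim24} to pass from automorphisms to line bundles. We go the other way: we first make the Picard space act on $X$, and then obtain $P$ as the image of this action.

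\subsubsection{The rational action}
Koll\'ar's theorems on higher direct images imply that the sheaves $R^if_*\cO_X$ are locally free (Proposition~\ref{locallyfree}). Hence $J:=\Pic^0_{X/B}$ is a smooth group algebraic space, which need not be separated. On the generic fiber $\varphi_L$ is an isogeny, and an isogeny in the opposite direction gives a rational action of $J$ on $X$.

\subsubsection{Regularity}
The next step is the analogue of Koll\'ar's regularity criterion for the space $J$ and for klt pairs (Theorem~\ref{regularaction}). Our argument also keeps track of the polarization, which is needed later. Over a strictly henselian discrete valuation ring $R$, an element of $J(R)$ can fail to act regularly for two reasons. It can move a component of the special fiber, and it can change the polarization by a vertical divisor. These two defects define homomorphisms from $J(R)$ to a finite group and to a finitely generated abelian group. Both vanish because $J(R)$ is divisible.

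\subsubsection{The image}
We obtain a homomorphism $\rho\colon J\to\Aut_{X/B}$ such that $\varphi_L\circ\rho$ is multiplication by a positive integer. From this identity and the rigidity of automorphisms of finite order, we deduce that $\rho$ is \'etale onto an open subscheme of the closure of $A$ (Proposition~\ref{etale}). This open subscheme is $P$.

\subsection{Notation and conventions}
A variety is an integral separated scheme of finite type over $\CC$. For singularities of pairs we follow \cite{KM98}; the boundary $\Delta$ is an effective $\QQ$-divisor. Subscripts denote base change, and pullbacks of $L$ are again denoted by $L$. Fibers are always scheme-theoretic. We write $[n]$ for multiplication by $n$ and $\Cl$ for the divisor class group.

For a flat projective morphism $X\to B$, the functor $\Aut_{X/B}$ is represented by an open subscheme of the Hilbert scheme of $X\times_BX$ over $B$. Thus it is separated, and its connected components are quasi-projective over $B$.

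\section{Recollection of Calabi--Yau fibrations and Picard spaces}\label{recollection}

From now on we fix a flat Calabi--Yau fibration $f\colon(X,\Delta)\to B$ and an $f$-ample line bundle $L$. The variety $X$ has rational singularities, so it is Cohen--Macaulay \cite[Theorem~5.22]{KM98}. By flat descent, $B$ is normal and Cohen--Macaulay. We also fix a projective log resolution
$$\mu\colon X'\longrightarrow X,\qquad K_{X'}+\Delta'=\mu^*(K_X+\Delta),$$
such that the components of $\Delta'$ with positive coefficient are pairwise disjoint \cite[Proposition~2.36]{KM98}.

\subsection{The generic fiber}
The following fact is a known consequence of the work of Kawamata \cite{Kaw85} and Ambro \cite{Amb05}; see also \cite{Xu20}.

\begin{proposition}\label{genericfiber}
The group $A$ is an abelian variety, and $\varphi_L\colon A\to\Pic^0(X_\eta)$ is an isogeny.
\end{proposition}

\begin{proof}
We may work with the geometric generic fiber $(F,\Delta_F)$, which is a projective klt pair with $K_F+\Delta_F\sim_\QQ0$. Then $A$ is an abelian variety by \cite[Proposition~4.6]{Amb05}. As $F$ is normal, $\Pic^0(F)$ is an abelian variety too, so the pointed morphism $\varphi_L$ is a homomorphism. Its kernel acts faithfully on $\mathbb{P}(H^0(F,L^n))$ for $n\gg0$, hence is finite.

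It remains to see that $\dim A\geq\dim\Alb(F)$. By \cite[Theorem~0.1]{Amb05}, there is an isogeny $A_1\to\Alb(F)$ such that the pullback of $(F,\Delta_F)$ is isomorphic over $A_1$ to a product $(F_1,\Delta_1)\times A_1$. An invariant vector field on $A_1$ lifts to a vector field on this product which is tangent to the boundary. Averaging the lift over the Galois group of the isogeny, we get a vector field on $F$ which is tangent to $\Supp\Delta_F$ and has the prescribed image on $\Alb(F)$. So $\Lie A\to\Lie\Alb(F)$ is surjective.
\end{proof}

\subsection{Higher direct images}
The next proof combines Koll\'ar's torsion-freeness and splitting theorems with duality. This way of using them goes back to \cite[\S~3]{Kol86}; compare \cite{Mat05} for Lagrangian fibrations.

\begin{proposition}\label{locallyfree}
The sheaves $R^if_*\cO_X$ are locally free.
\end{proposition}

\begin{proof}
We may assume that $B$ is affine and $K_X+\Delta\sim_\QQ0$. The divisor $G:=-\lfloor\Delta'\rfloor$ is effective and $\mu$-exceptional, and
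$$G-(K_{X'}+\{\Delta'\})=-\mu^*(K_X+\Delta)\sim_\QQ0.$$
Hence $R\mu_*\cO_{X'}(G)=\cO_X$ by the Kawamata--Viehweg vanishing theorem. The sheaves
$$R^if_*\cO_X=R^i(f\mu)_*\cO_{X'}(G)$$
are torsion-free by Koll\'ar's theorem, in the form \cite[Theorem~6.3~(i)]{Fuj11}, applied to the pair $(X',\{\Delta'\})$, whose boundary has simple normal crossings and coefficients less than one.

Since $X$ has rational singularities, $R\mu_*\omega_{X'}=\omega_X$. By \cite[Theorem~3.1]{Kol86}, applied to a projective compactification of $X'\to B$, we have $Rf_*\omega_X\cong\bigoplus_jR^jf_*\omega_X[-j]$. Let $d$ be the relative dimension of $f$. As $X$ and $B$ are Cohen--Macaulay, Grothendieck duality gives
$$Rf_*\cO_X\cong\bigoplus_jR\mathcal{H}om(R^jf_*\omega_X,\omega_B)[j-d].$$
For $k>0$, the sheaf $\mathcal{E}xt^k(R^jf_*\omega_X,\omega_B)$ is thus a torsion direct summand of a torsion-free sheaf, so it is zero. Therefore $R^jf_*\omega_X$ and its $\omega_B$-dual $R^{d-j}f_*\cO_X$ are maximal Cohen--Macaulay or zero, and $Rf_*\cO_X$ is the direct sum of its shifted cohomology sheaves.

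Finally, $Rf_*\cO_X$ is a perfect complex because $f$ is flat. So each $R^if_*\cO_X$ has finite projective dimension, and it is locally free by the Auslander--Buchsbaum formula.
\end{proof}

\subsection{The Picard space}
By Proposition~\ref{locallyfree}, the following lemma applies to $f$.

\begin{lemma}\label{picard}
Let $S$ be an excellent noetherian $\QQ$-scheme and let $h\colon Y\to S$ be a flat projective morphism such that $h_*\cO_Y=\cO_S$ and all $R^ih_*\cO_Y$ are locally free.
\begin{itemize}
\item[(1)] The identity components of the fibers of the algebraic space $\Pic_{Y/S}$ form an open subgroup $\Pic^0_{Y/S}$, which is smooth over $S$ with Lie algebra $R^1h_*\cO_Y$.
\item[(2)] For $n>0$, the endomorphism $[n]$ of $\Pic^0_{Y/S}$ is \'etale and surjective.
\item[(3)] For a strictly henselian local ring $R$ over $S$, we have $\Pic_{Y/S}(R)=\Pic(Y_R)$, and the group $\Pic^0_{Y/S}(R)$ is divisible.
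\end{itemize}
\end{lemma}

\begin{proof}
Locally on $S$, the complex $Rh_*\cO_Y$ is a sum of shifted vector bundles, so the $R^ih_*\cO_Y$ commute with base change. By Artin's theorem, $\Pic_{Y/S}$ is an algebraic space locally of finite type over $S$, and its Lie algebra is $R^1h_*\cO_Y$, see \cite[\S~8.3, Theorem~1 and \S~8.4, Theorem~1]{BLR}. The first assertion of (3) follows from \cite[\S~8.1, Proposition~4]{BLR}.

Let $(C,\mathfrak{m})$ be an artinian local ring over $S$ with algebraically closed residue field. The exponential identifies the group of line bundles on $Y_C$ that are trivial on the closed fiber with
$$H^1(Y_C,\mathfrak{m}\cO_{Y_C})=H^1(Y_C,\cO_{Y_C})\otimes_C\mathfrak{m}.$$
A surjection of such rings induces a surjection on these groups. So the open subspace $G\subset\Pic_{Y/S}$ where $\Pic_{Y/S}\to S$ is smooth contains the identity section. Every point of $G$ lies on an \'etale-local section of $G$, and translations by sections preserve $G$, as does inversion. Hence $G$ is a subgroup.

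Working \'etale locally on $S$, choose an affine scheme $U$, \'etale over $G$, with a section $u$ lifting the identity. The union $U^0$ of the connected components of the fibers of $U\to S$ that meet $u$ is open \cite[15.6.5]{EGAIV3}. The sum map $U^0\times_SU^0\to G$ is smooth, and on each geometric fiber its image is the identity component. This proves (1).

Assertion (2) can be checked on the fibers, which are connected commutative algebraic groups in characteristic zero. An \'etale surjection onto $\Spec R$ has a section, which gives the rest of (3).
\end{proof}

\subsection{Two criteria for automorphisms}
The first criterion is due to Matsusaka and Mumford \cite{MM64}.

\begin{lemma}\label{MM}
Let $Y\to T$ be a projective morphism of noetherian schemes, with $Y$ normal and integral. Let $g$ be a birational self-map of $Y$ over $T$ that is an isomorphism in codimension one. If there are relatively ample line bundles $L_1$ and $L_2$ with $g^*L_1=L_2$ in $\Cl(Y)$, then $g$ is an automorphism and $g^*L_1\cong L_2$.
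\end{lemma}

\begin{proof}
Sections of line bundles extend across closed subsets of codimension at least two. So $g$ induces an isomorphism between the relative section algebras of $L_1$ and $L_2$, and we take $\mathrm{Proj}$.
\end{proof}

\begin{lemma}\label{rigidity}
Let $(R,\mathfrak{m})$ be a complete noetherian local ring over $B$. An element $k\in\Aut_{X/B}(R)$ of finite order which is the identity on the closed fiber is the identity.
\end{lemma}

\begin{proof}
The $R$-linear operator $k^*-1$ on the structure sheaf $\cO$ of $X_{R/\mathfrak{m}^i}$ sends $\cO$ into $\mathfrak{m}\cO$, so it is nilpotent. A unipotent operator of finite order on a $\QQ$-vector space is trivial. Thus $k$ is the identity modulo every power of $\mathfrak{m}$.
\end{proof}

\section{Action of the Picard space}\label{sectionaction}
In this section, we define a rational action of the Picard space on $X$ and prove that it is regular. We first work over a discrete valuation ring and then extend across codimension two.

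\subsection{The setup}
Put $J:=\Pic^0_{X/B}$. The formula $g\mapsto g^*L\otimes L^{-1}$ defines a morphism
$$\varphi_L\colon\Aut_{X/B}\longrightarrow\Pic_{X/B}.$$
By Proposition~\ref{genericfiber}, we can fix an integer $m>0$ and an isogeny
$$\psi\colon J_\eta\longrightarrow A\qquad\text{with}\qquad\varphi_L\circ\psi=[m].$$

\subsection{The action in codimension one}\label{codimone}
Let $V$ be a variety, smooth over $B$, and let $\xi\in V$ be a point of codimension one that does not lie over $\eta$. Its image in $B$ has codimension one. Let $R$ be a strict henselization of $\cO_{V,\xi}$, and let $K$ be its fraction field. The scheme $Y:=X_R$ is normal and integral. We denote the irreducible components of its special fiber by $E_1,\dots,E_s$.

A point $x\in J(R)$ gives a line bundle $M_x$ on $Y$, by Lemma~\ref{picard}~(3). It also gives an automorphism $g_x:=\psi(x_K)$ of $Y_K$, which we view as a birational self-map of $Y$. Both depend on $x$ homomorphically.

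\begin{lemma}\label{small}
For every $x\in J(R)$, the map $g_x$ is an isomorphism in codimension one and sends each $E_i$ to itself.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of components of the special fiber of $X'_R$ whose coefficient in $\Delta'_R$ is nonnegative. We view $\Sigma$ as a finite set of valuations of the function field of $Y$. It contains the $E_i$, because $\Delta$ is effective.

\begin{claim}\label{permutes}
The group $A(K)$ permutes $\Sigma$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{permutes}]
After shrinking $B$ around the image of $\xi$, we may assume that $B$ is smooth, that $K_B\sim0$, and that $r(K_X+\Delta)\sim0$ for some $r>0$ with $r\Delta$ integral. Let $\omega$ be a generator of $\cO_X(r(K_{X/B}+\Delta))$, viewed as a rational relative pluricanonical form. The group $A$ acts on the line $H^0(X_\eta,r(K_{X_\eta}+\Delta_\eta))$ through a character. An abelian variety has no nontrivial characters, so $A$ fixes $\omega$.

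Let $g\in A(K)$. Among the \'etale neighborhoods of $(V,\xi)$ whose limit is $\Spec R$, choose a connected affine one $(W,w)$ such that $g$ is defined over the function field of $W$, the components of the fiber $X'_w$ are geometrically irreducible, and $W$ has a nowhere vanishing volume form $\beta$. The pluricanonical form $\omega\otimes\beta^r$ on $X_W$ has divisor $-r\Delta_W$ and is fixed by $g$. The discrepancy of a divisor over $(X_W,\Delta_W)$ is the order of this form along it, divided by $r$. Hence $g$ permutes the set $\Sigma_W$ of divisorial valuations of $X_W$ which have discrepancy at most zero and have center $w$ on $W$.

The divisor $\Delta'_W$ has simple normal crossings, its coefficients are less than one, and its components with positive coefficient are disjoint. So every exceptional divisor over $X'_W$ has positive discrepancy \cite[Corollary~2.31]{KM98}. Therefore $\Sigma_W$ is the set of components of $X'_w$ with nonnegative coefficient in $\Delta'_W$. As these components are geometrically irreducible, each valuation in $\Sigma_W$ has a unique extension to the function field of $Y$ that dominates $R$, and these extensions are the elements of $\Sigma$. Thus $g$ permutes $\Sigma$.
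\end{proof}

We get a homomorphism from the divisible group $J(R)$ to the finite group of permutations of $\Sigma$, and it must be trivial. So $g_x$ induces an automorphism of the local ring of $Y$ at the generic point of each $E_i$. All other codimension one points of $Y$ lie in $Y_K$, where $g_x$ is an automorphism.
\end{proof}

By Lemma~\ref{small}, the group $J(R)$ acts on $\Cl(Y)$. We use additive notation in this group.

\begin{proposition}\label{overdvr}
For every $x\in J(R)$, the map $g_x$ is an automorphism of $Y$, and $\varphi_L(g_x)=mx$ in $\Pic_{X/B}(R)$.
\end{proposition}

\begin{proof}
Let $\Phi$ be the kernel of $\Cl(Y)\to\Cl(Y_K)$. It is generated by the $E_i$, so $J(R)$ acts trivially on it by Lemma~\ref{small}. As $\Phi$ is finitely generated and $J(R)$ is divisible, every homomorphism $J(R)\to\Phi$ is zero. We use this twice.

The connected group $A$ acts on the abelian variety $\Pic^0(X_\eta)$ by group automorphisms, hence trivially. So, for fixed $y\in J(R)$, the map $x\mapsto g_x^*M_y-M_y$ takes values in $\Phi$. It is a cocycle for a trivial action, that is, a homomorphism. Therefore
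\begin{equation}\label{fixM}
g_x^*M_y=M_y\qquad\text{for all }x,y\in J(R).
\end{equation}

Next, put $z(x):=g_x^*L-L-M_{mx}$. It lies in $\Phi$ because $\varphi_L\circ\psi=[m]$. By \eqref{fixM},
$$g_{x+y}^*L=g_y^*\bigl(L+M_{mx}+z(x)\bigr)=L+M_{my}+z(y)+M_{mx}+z(x).$$
So $z$ is a homomorphism, and hence $g_x^*L=L+M_{mx}$.

The line bundle $L\otimes M_{mx}$ is ample, since $M_{mx}$ is algebraically trivial on the special fiber. We conclude by Lemma~\ref{MM}.
\end{proof}

\subsection{Regularity of the action}

\begin{theorem}\label{regularaction}
The isogeny $\psi$ extends uniquely to a homomorphism $\rho\colon J\to\Aut_{X/B}$, and
$$\varphi_L\circ\rho=[m].$$
\end{theorem}

\begin{proof}
As $\Aut_{X/B}$ is separated, a morphism to it from an algebraic space smooth over $B$ is determined by its generic fiber. So $\rho$ is unique, it is a homomorphism if it exists, and it can be constructed \'etale locally on $J$. The identity $\varphi_L\circ\rho=[m]$ is \'etale local as well. Since $\Pic_{X/B}$ need not be separated, we have to prove this identity along with the existence.

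Let $V$ be an affine variety, \'etale over $J$, such that the composite of $V\to J$ with $[m]$ is represented by a line bundle $M$ on $X_V$. Such $V$ cover $J$, and they are normal.

Let $\xi\in V$ be a codimension one point not lying over $\eta$, and apply Proposition~\ref{overdvr} to the tautological point $x\in J(R)$. By a limit argument, $g_x$ comes from an automorphism over an \'etale neighborhood of $\xi$ which extends $\psi$ and whose image under $\varphi_L$ is the class of $M$. By uniqueness, it descends to a Zariski neighborhood of $\xi$. We also spread out $\psi$ from the generic fiber. In this way we obtain an open subset $j\colon V^\circ\hookrightarrow V$, with complement of codimension at least two, and an automorphism $g$ of $X_{V^\circ}$ which extends $\psi$ and satisfies $\varphi_L(g)=[M]$. This means that
\begin{equation}\label{withN}
g^*L\cong L\otimes M\otimes f^*N
\end{equation}
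for a line bundle $N$ on $V^\circ$.

We claim that $N$ extends to a line bundle on $V$. For $n\gg0$, the direct images $\mathcal{E}_n$ of $L^n$ and $\mathcal{F}_n$ of $(L\otimes M)^n$ on $V$ are nonzero and locally free, because $f$ is flat and both line bundles are relatively ample. By \eqref{withN}, we have $\mathcal{E}_n\cong\mathcal{F}_n\otimes N^n$ on $V^\circ$. As $V$ is normal, it follows that $\mathcal{E}_n\cong\mathcal{F}_n\otimes j_*(N^n)$. So $j_*(N^n)$ is locally a direct summand of a free module, and hence is a line bundle. Writing $N=N^{n+1}\otimes N^{-n}$ proves the claim.

Since $f$ is flat, the complement of $X_{V^\circ}$ in the normal variety $X_V$ has codimension at least two. By Lemma~\ref{MM}, $g$ extends to an automorphism of $X_V$ for which \eqref{withN} holds over all of $V$.
\end{proof}

\section{The translation group scheme}\label{sectiongroup}
We keep the notation of Section~\ref{sectionaction}. In this section, we show that the image of $\rho$ is a smooth subgroup scheme of $\Aut_{X/B}$, and we prove the remaining assertions of Theorem~\ref{main}.

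\subsection{The image of the action}
Let $\overline{A}\subset\Aut_{X/B}$ be the closure of $A$, with its reduced structure. It is integral and quasi-projective over $B$. Since $J$ is smooth over $B$, the morphism $\rho$ factors through $\overline{A}$.

\begin{proposition}\label{etale}
The morphism $\rho\colon J\to\overline{A}$ is \'etale.
\end{proposition}

\begin{proof}
Let $x\in J(\CC)$, and let $R$ be the completed local ring of $\overline{A}$ at $\rho(x)$. We have to show that $\rho^*\colon R\to\widehat{\cO}_{J,x}$ is bijective. It is surjective: $\rho$ is unramified, because $\varphi_L\circ\rho=[m]$ is \'etale.

Let $g\in\Aut_{X/B}(R)$ be the tautological point. The point $\varphi_L(g)\in\Pic_{X/B}(R)$ reduces to $mx$, so it lies in the open subgroup $J$. As $[m]$ is \'etale, there is a point $y\in J(R)$ which reduces to $x$ and satisfies $my=\varphi_L(g)$. Put
$$k:=g\cdot\rho(y)^{-1}\in\Aut_{X/B}(R).$$
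Then $k$ is the identity on the closed fiber.

The ring $R$ is reduced, and its minimal primes lie over the generic point of $\overline{A}$. At each of them, $k$ is a point of $A$, where $\varphi_L$ is a homomorphism, and $\varphi_L(k)=\varphi_L(g)-my=0$. Let $n$ be the degree of the isogeny $\varphi_L|_A$. Then $k^n=1$ at every minimal prime of $R$, and hence over $R$ by separatedness. Lemma~\ref{rigidity} gives $k=1$, that is, $g=\rho(y)$. So $y$ defines a left inverse of $\rho^*$, and $\rho^*$ is injective.
\end{proof}

\begin{theorem}\label{groupscheme}
The open subscheme $P:=\rho(J)\subset\overline{A}$ is the unique locally closed subgroup scheme of $\Aut_{X/B}$ that is smooth over $B$ with connected fibers and generic fiber $A$. It is commutative and quasi-projective over $B$, it preserves each component of $\Delta$, and $\varphi_L\colon P\to J$ is an \'etale surjective homomorphism.
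\end{theorem}

\begin{proof}
By Proposition~\ref{etale}, $\rho\colon J\to P$ is an \'etale cover. So $P$ is the sheaf-theoretic image of the homomorphism $\rho$, and it is a commutative subgroup scheme, smooth over $B$ with connected fibers. It is quasi-projective because $\overline{A}$ is. The assertions on $\varphi_L$ follow from $\varphi_L\circ\rho=[m]$ and Lemma~\ref{picard}~(2).

Let $P'$ be another subgroup scheme with the stated properties. It is integral, so it is contained in $\overline{A}$. Then $P'\cap P$ is an open subgroup of $P'$, and it equals $P'$ because the fibers are connected. The fibers of $P'$ and $P$ have the same dimension, so $P'=P$.

Let $E$ be a component of $\Delta$. The scheme $P\times_BE$ is integral, so the closure $E'$ of its image under the action is an irreducible subset of $X$ containing $E$. As $A$ preserves $E_\eta$, which may be empty, we have $E'\neq X$. Hence $E'=E$.
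\end{proof}

By uniqueness, the formation of $P$ commutes with \'etale base change.

\subsection{Stabilizers}

\begin{proposition}\label{stabilizers}
For every closed point $x\in X$ with image $b\in B$, the stabilizer $H\subset P_b$ of $x$ is affine.
\end{proposition}

\begin{proof}
This is the usual argument for faithful actions. By \cite[III, \S~3, 8]{DG70}, $H$ has a connected subgroup $H_0$ such that $\cO(H_0)=\CC$ and $H/H_0$ is affine. Let $Z\subset X_b$ be the closed subscheme fixed by $H_0$. For a closed point $z\in Z$, the automorphism group of each infinitesimal neighborhood of $z$ in $X_b$ is affine, so $H_0$ acts trivially on it. Hence $Z$ is also an open subscheme of $X_b$. As $X_b$ is connected and $x\in Z$, we get $Z=X_b$. But $P_b$ is a subgroup of $\Aut(X_b)$, so $H_0$ is trivial.
\end{proof}

\subsection{Relation with N\'eron models}
The comparison below passes through the Picard space, as in Raynaud's description of N\'eron models \cite{Ray70}.

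\begin{proposition}\label{neron}
Let $D\in B$ be a point of codimension one, and let $\mathcal{N}$ be the N\'eron model of $A$ over $\cO_{B,D}$. The canonical homomorphism $P_{\cO_{B,D}}\to\mathcal{N}$ is an isomorphism onto the identity component of $\mathcal{N}$.
\end{proposition}

\begin{proof}
We may pass to the strict henselization $R$ of $\cO_{B,D}$. Let $K$ be its fraction field and let $\kappa$ be its residue field, which is algebraically closed. Let $\mathcal{N}'$ be the N\'eron model of $J_K$. The N\'eron mapping property and \'etale descent give a homomorphism $J_R\to\mathcal{N}'$.

\begin{claim}\label{fg}
The cokernel of $J(R)\to J(K)$ is finitely generated.
\end{claim}

\begin{proof}[Proof of Claim~\ref{fg}]
The scheme $Y':=X'_R$ is regular and flat over $R$. Since $R\mu_*\cO_{X'}=\cO_X$, Lemma~\ref{picard} applies to it, and $\mu^*\colon J_R\to J':=\Pic^0_{Y'/R}$ is an isomorphism on Lie algebras. So $\mu^*$ is \'etale and surjective, and $J(R)\to J'(R)$ is surjective. On the generic fiber $\mu^*$ is also injective, by the projection formula, so $J(K)=J'(K)$.

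Since $\Br(K)=0$, every element of $J'(K)$ is represented by a line bundle on $Y'_K$. This line bundle extends to the regular scheme $Y'$. So the cokernel in question is a subquotient of $\Pic(Y')/J'(R)$. The latter group embeds in the N\'eron--Severi group of $Y'_\kappa$, which is finitely generated \cite[expos\'e~XIII, th\'eor\`eme~5.1]{SGA6}.
\end{proof}

The reduction map $J(K)=\mathcal{N}'(R)\to\mathcal{N}'(\kappa)$ is surjective. By Claim~\ref{fg}, the cokernel of $J_\kappa\to\mathcal{N}'_\kappa$ is an algebraic group whose group of $\kappa$-points is finitely generated. The points of its identity component form a divisible group, so this cokernel is finite. As $J_\kappa$ and $\mathcal{N}'_\kappa$ have the same dimension, the kernel is finite too.

The isogeny $\varphi_L$ extends to $\mathcal{N}_R\to\mathcal{N}'$. The two composites
$$P_R\longrightarrow\mathcal{N}_R\longrightarrow\mathcal{N}'\qquad\text{and}\qquad P_R\xrightarrow{\ \varphi_L\ }J_R\longrightarrow\mathcal{N}'$$
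agree on the generic fiber, hence everywhere. So $P_\kappa\to\mathcal{N}_\kappa$ has finite kernel, and $P_R\to\mathcal{N}_R$ is \'etale. Being also separated and birational, it is an open immersion. Its image is the identity component because $P_\kappa$ is connected.
\end{proof}

\subsection{The smooth locus}
Let $X^{\mathrm{sm}}\subset X$ be the open subset where $f$ is smooth.

\begin{proposition}\label{smoothlocus}
Assume that $f$ is an abelian fibration. For every closed point $x\in X^{\mathrm{sm}}$ with image $b\in B$, the orbit map $P_b\to X_b$, $g\mapsto gx$, is an open immersion.
\end{proposition}

\begin{proof}
After an \'etale base change, there is a section $s\colon B\to X^{\mathrm{sm}}$ through $x$. The orbit map $o\colon P\to X^{\mathrm{sm}}$ of $s$ is an isomorphism on generic fibers. By equivariance, $o$ is \'etale away from the fibers over the zero locus $Z\subset B$ of the determinant of
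$$\Lie P\longrightarrow s^*T_{X^{\mathrm{sm}}/B}.$$
If $Z$ is nonempty, it contains a point $D$ of codimension one. Over $\cO_{B,D}$, the inverse of $o_\eta$ extends to a morphism $X^{\mathrm{sm}}\to\mathcal{N}$ by the N\'eron mapping property. Its composite with $o$ is the open immersion of Proposition~\ref{neron}. So $o$ is unramified over $D$, which contradicts $D\in Z$. Thus $o$ is \'etale, separated and birational, hence an open immersion.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Applications}\label{sectionapplications}

\subsection{Weak abelian fibrations}
Following \cite[\S~7.1]{Ngo10}, a weak abelian fibration consists of a proper morphism $X\to B$ and a smooth commutative group scheme $P\to B$ acting on $X$, subject to three conditions: the two morphisms have the same relative dimension, the stabilizers are affine, and the Tate module of $P$ is polarizable. Let $\delta(b)$ be the dimension of the largest connected affine subgroup of $P_b$. The fibration is \emph{$\delta$-regular} if, for every $i$, the locus where $\delta\geq i$ has codimension at least $i$ in $B$.

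\begin{corollary}\label{weakabelian}
If the flat Calabi--Yau fibration $f$ is an abelian fibration, then $(X,P,B)$ is a weak abelian fibration.
\end{corollary}

\begin{proof}
The first condition is clear, and the second is Proposition~\ref{stabilizers}. By the theorem of Ancona and Fr\u{a}\c{t}il\u{a} \cite{AFr24}, the Tate module of a smooth quasi-projective commutative group scheme with connected fibers is polarizable.
\end{proof}

In particular, when $X$ is smooth, Ng\^o's support inequality \cite[\S~7.2]{Ngo10} applies to $f$. By Theorem~\ref{main}~(1), the number $\delta(b)$ which enters it is the dimension of the affine part of $\Pic^0(X_b)$, so it depends only on the fiber.

\subsection{Lagrangian fibrations of symplectic varieties}
A symplectic variety in the sense of \cite{Bea00} has canonical singularities and trivial canonical class, so Theorem~\ref{main} applies with $\Delta=0$. Once the group is available, $\delta$-regularity follows by an argument of Ng\^o; compare \cite[\S~3]{MaMi22} for the singular case.

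\begin{corollary}\label{lagrangian}
Let $X$ be a symplectic variety, let $B$ be a smooth variety, and let $f\colon X\to B$ be a flat projective morphism with connected fibers whose general fiber is Lagrangian. Then $(X,P,B)$ is a $\delta$-regular weak abelian fibration, and $\Lie P\cong\Omega^1_B$.
\end{corollary}

\begin{proof}
Let $\sigma$ be the symplectic form on the regular locus of $X$, and let $T_{X/B}$ be the sheaf of $\cO_B$-linear derivations of $\cO_X$. For a local one-form $\alpha$ on $B$, the vector field $v_\alpha$ defined by $\iota_{v_\alpha}\sigma=f^*\alpha$ extends across the singular locus by normality. It is vertical because the general fiber is Lagrangian. These fields span the tangent space of a general fiber at a general point. So the abelian variety $A$ has a dense orbit on the geometric generic fiber, and $f$ is an abelian fibration. Thus Corollary~\ref{weakabelian} applies.

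We have $\Lie P\subset f_*T_{X/B}$, with equality at $\eta$. The differential $f_*T_{X/B}\to R^1f_*\cO_X$ of $\varphi_L$ restricts to an isomorphism on $\Lie P$, so $\Lie P$ is a direct summand. As $f_*T_{X/B}$ is torsion-free, $\Lie P=f_*T_{X/B}$.

The map $\Omega^1_B\to f_*T_{X/B}$, $\alpha\mapsto v_\alpha$, is an isomorphism at $\eta$. To see that it is an isomorphism everywhere, we must check that a rational one-form $\alpha$ on $B$ is regular if $f^*\alpha$ is regular on the regular locus of $X$. At a general point of a prime divisor of $X$ lying over a prime divisor $\{t=0\}$ of $B$, there are analytic coordinates in which $f$ is given by $(u,y_2,\dots,y_n,\dots)\mapsto(t,y_2,\dots,y_n)$ with $t=u^e$. For $\alpha=a\,dt+\sum b_i\,dy_i$ we have $f^*\alpha=e\,a\,u^{e-1}du+\sum b_i\,dy_i$. The orders of $a$ and $b_i$ along $\{u=0\}$ are multiples of $e$, so they are nonnegative if $f^*\alpha$ is regular. Hence $\Omega^1_B\cong\Lie P$.

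Let $W_i\subset X$ be the closed set of points whose stabilizer has dimension at least $i$. By Borel's fixed point theorem, $f(W_i)$ contains the locus where $\delta\geq i$. Let $Z$ be an irreducible component of $f(W_i)$. By \cite[Theorem~2.3]{Kal06}, $X$ is a finite union of smooth locally closed Poisson subvarieties on which the Poisson structure is nondegenerate. So there is a smooth locally closed subvariety $W\subset W_i$ which lies in one of them, say $S$, and whose image is a dense subset of $Z$. Choose a general point $x\in W$ and put $b=f(x)$, so that $T_xW\to T_bZ$ is surjective.

The Lie algebra of the stabilizer of $x$ is a subspace of $T_b^*B$ of dimension at least $i$. Let $h$ be a local function on $B$ such that $dh_b$ lies in this subspace. The Hamiltonian vector field of $h\circ f$ vanishes at $x$. Therefore $d(h\circ f)$ vanishes on $T_xS\supset T_xW$, and $dh_b$ vanishes on $T_bZ$. This shows that $\codim Z\geq i$.
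\end{proof}

\subsection{Albanese morphisms of degenerate fibers}
For klt Calabi--Yau pairs, the isotriviality of the Albanese morphism is due to Kawamata \cite{Kaw85} and Ambro \cite{Amb05}. It passes to normal degenerations, whatever their singularities.

\begin{corollary}\label{albanese}
Let $X_b$ be a normal closed fiber of a flat Calabi--Yau fibration, let $a\colon X_b\to\Alb(X_b)=\Pic^0(X_b)^\vee$ be its Albanese morphism, and let $F:=a^{-1}(0)$. Then $P_b$ is an abelian variety, $a$ is equivariant for an isogeny $P_b\to\Alb(X_b)$, and
$$X_b\times_{\Alb(X_b)}P_b\cong F\times P_b.$$
\end{corollary}

\begin{proof}
As $X_b$ is normal and connected, $\Pic^0(X_b)$ is an abelian variety. So is the isogenous group $P_b$. An orbit map $o\colon P_b\to X_b$ is finite by Proposition~\ref{stabilizers}, so $o^*L$ is ample. The composite
$$P_b\xrightarrow{\ \varphi_L\ }\Pic^0(X_b)\xrightarrow{\ o^*\ }\Pic^0(P_b)$$
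is the polarization defined by $o^*L$, hence $o^*$ is an isogeny. By the rigidity lemma, $a$ is equivariant for a homomorphism $P_b\to\Alb(X_b)$. This homomorphism is a translate of $a\circ o$, so it is the dual of $o^*$. The map $(y,g)\mapsto(gy,g)$ gives the required isomorphism.
\end{proof}

\begin{remark}\label{lc}
Bernasconi, Filipazzi, Patakfalvi and Tsakanikas \cite{BFPT24} construct log canonical $K$-trivial varieties whose Albanese morphism is not isotrivial. By Corollary~\ref{albanese}, none of them is a fiber of a flat Calabi--Yau fibration. The same proof shows that Theorem~\ref{main}~(1) fails for log canonical pairs, already when $B$ is a point.
\end{remark}

\subsection{Multiplicities of fibers}
We end with the answer to \cite[(6.3)]{Kol25}. As in that paper, a minimal model over a curve is a proper model with terminal singularities whose canonical class is numerically trivial on the fibers. The example is a cyclic quotient of the kind considered in \cite[\S~3]{Kol25}.

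\begin{proposition}\label{multiplicities}
There is an abelian threefold over $\CC(s)$ with a projective minimal model $X\to\mathbb{A}^1_s$ such that the multiplicities of the components of the fiber over $s=0$ form the set $\{2,3,6\}$.
\end{proposition}

\begin{proof}
Let $E$ be the elliptic curve with an action of $\mu_6$, and let $\zeta=e^{2\pi i/6}$ act on $E^3\times\mathbb{A}^1_t$ by $(\zeta^3,\zeta^4,\zeta^4,\zeta)$. Let $Q$ be the quotient, viewed over $\mathbb{A}^1_s$ with $s=t^6$. Over $s\neq0$ it is an abelian scheme. At a fixed point, the element $\zeta^k$ acts on the tangent space with the following weights and ages:
$$\begin{array}{c|ccccc}
k&1&2&3&4&5\\ \hline
\text{weights}&\frac16(3,4,4,1)&\frac16(0,2,2,2)&\frac16(3,0,0,3)&\frac16(0,4,4,4)&\frac16(3,2,2,5)\\[2pt]
\text{age}&2&1&1&2&2
\end{array}$$
The action is free in codimension one and preserves the volume form. So $K_Q\sim0$, the singularities of $Q$ are canonical, and the fiber $\{s=0\}$ is irreducible of multiplicity $6$.

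The singularities of $Q$ are analytically toric. Their crepant exceptional divisors are the monomial valuations given by the elements of age one in the stabilizers \cite[\S~4]{Rei87}. These elements are $\zeta^2$ and $\zeta^3$, and the corresponding valuations take the values $2$ and $3$ on $s=t^6$. By \cite[Corollary~1.4.3]{BCHM10}, there is a projective birational morphism $X\to Q$ which extracts exactly the crepant divisors. Then $X$ is terminal, $K_X\sim0$, and $X\to Q$ is an isomorphism over $s\neq0$. The fiber of $X$ over $s=0$ has the stated multiplicities.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Amb05]{Amb05} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005), 385--403.

\bibitem[AFr24]{AFr24} G.~Ancona and D.~Fr\u{a}\c{t}il\u{a}, \emph{Ng\^o's support theorem and polarizability of quasi-projective commutative group schemes}, \'Epijournal G\'eom. Alg\'ebrique \textbf{8} (2024).

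\bibitem[AF16]{AF16} D.~Arinkin and R.~Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. \textbf{165} (2016), 2991--3042.

\bibitem[Bea00]{Bea00} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000), 541--549.

\bibitem[BFPT24]{BFPT24} F.~Bernasconi, S.~Filipazzi, Zs.~Patakfalvi and N.~Tsakanikas, \emph{A counterexample to the log canonical Beauville--Bogomolov decomposition}, arXiv:2407.17260.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[dCKS26]{dCKS26} M.~A.~de Cataldo, Y.-J.~Kim and C.~Schnell, \emph{Meromorphic group actions and the support theorem for Lagrangian fibrations}, arXiv:2607.12312.

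\bibitem[DG70]{DG70} M.~Demazure and P.~Gabriel, \emph{Groupes alg\'ebriques. Tome I}, Masson and North-Holland, 1970.

\bibitem[EGAIV$_3$]{EGAIV3} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[Fuj11]{Fuj11} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem[Hol19]{Hol19} D.~Holmes, \emph{N\'eron models of jacobians over base schemes of dimension greater than 1}, J. Reine Angew. Math. \textbf{747} (2019), 109--145.

\bibitem[Kal06]{Kal06} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006), 135--156.

\bibitem[Kaw85]{Kaw85} Y.~Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. \textbf{363} (1985), 1--46.

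\bibitem[Kim24]{Kim24} Y.-J.~Kim, \emph{The N\'eron model of a higher-dimensional Lagrangian fibration}, arXiv:2410.21193.

\bibitem[Kol86]{Kol86} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves II}, Ann. of Math. \textbf{124} (1986), 171--202.

\bibitem[Kol25]{Kol25} J.~Koll\'ar, \emph{N\'eron models, minimal models, and birational group actions}, arXiv:2502.13800.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Mar96]{Mar96} D.~Markushevich, \emph{Lagrangian families of Jacobians of genus 2 curves}, J. Math. Sci. \textbf{82} (1996), 3268--3284.

\bibitem[MM64]{MM64} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964), 668--684.

\bibitem[Mat05]{Mat05} D.~Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. \textbf{127} (2005), 243--259.

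\bibitem[MaMi22]{MaMi22} M.~Mauri and L.~Migliorini, \emph{Hodge-to-singular correspondence for reduced curves}, arXiv:2205.11489.

\bibitem[Ng\^o10]{Ngo10} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[Ray70]{Ray70} M.~Raynaud, \emph{Sp\'ecialisation du foncteur de Picard}, Publ. Math. IH\'ES \textbf{38} (1970), 27--76.

\bibitem[Rei87]{Rei87} M.~Reid, \emph{Young person's guide to canonical singularities}, in Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Amer. Math. Soc., 1987, 345--414.

\bibitem[Sac24]{Sac24} G.~Sacc\`a, \emph{Compactifying Lagrangian fibrations}, arXiv:2411.06505.

\bibitem[SGA6]{SGA6} P.~Berthelot, A.~Grothendieck and L.~Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. \textbf{225}, Springer, 1971.

\bibitem[Xu20]{Xu20} J.~Xu, \emph{Homogeneous fibrations on log Calabi--Yau varieties}, Manuscripta Math. \textbf{162} (2020), 389--401.

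\end{thebibliography}

\end{document}
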